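\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\one}{{\bf 1}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
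\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Extended States for Weak Random Magnetic Fields\\ in Three and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the magnetic Laplacian on $\Z^d$, $d\ge3$, without a scalar potential. The phases on the edges are independent Gaussian variables with a small but fixed variance. We show that almost surely the absolutely continuous spectrum covers any prescribed compact interval inside the band that avoids the band centre. The proof carries the strategy of \cite{OA1} over to complex off-diagonal disorder and recasts it as a self-contained multi-scale analysis.
\end{abstract}

\section{Introduction}

A free quantum particle on $\Z^d$ has one band of absolutely continuous spectrum. A stationary random magnetic field is expected to localize the states near the ends of the band. If $d\ge3$ and the field is weak, the states in the interior should remain extended. In this paper we prove the existence of these extended states, in infinite volume and at a fixed strength of the field.

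The rigorous theory of random magnetic fields has mostly concerned the localized side. Localization near spectral edges was proved under a zero flux condition in \cite{KNNN}, for stationary vector potentials in \cite{GHK}, and for stationary fields by Erd\H os and Hasler \cite{EH2,EH3,EH1}. In two dimensions with a constant background field, the Hall conductance forces transport at some energy in each Landau band \cite{GKS,DGR}, but this does not determine the spectral type. Fields that are constant along one direction give absolutely continuous spectrum by a Fourier decomposition \cite{LWW}. To our knowledge, absolutely continuous spectrum was not known for a spinless particle in a stationary random magnetic field with short range correlations.

For a random \emph{potential}, diffusion was first established on long but finite time scales \cite{ESY,BDH}. A recent preprint of OpenAI \cite{OA1} obtains purely absolutely continuous spectrum, on a short interval near the bottom of the band, for a weak uniformly distributed potential. Yang and Yin \cite{YY} explain this argument, develop a Brownian version on finite tori, and describe concurrent work on Gaussian potentials.

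Our strategy comes from \cite{OA1}. One replaces the disorder by a self-consistent damping and then trades the damping for the true disorder little by little. Meanwhile one controls the fourth powers of the Green function, the linearized self-consistency equation, and a Dirichlet form supplied by the Ward identity, with a sharp constant at high frequencies. Also from \cite{OA1} are the removal of bad regions by unitarity, the decay estimate of Appendix \ref{app:ct}, and the rank argument of Subsection \ref{sec:final}. The Brownian formulation follows \cite{YY}; see also \cite{SW}. No theorem of these papers is used below.

A magnetic field differs from a potential in two respects. First, it breaks time reversal symmetry. The Green function is not symmetric, so the Markov chain defined by the Ward identity is not reversible, and the waves entering and leaving a bad region are different. Second, a phase acts on an edge, through an indefinite matrix of rank two. The self-energy and the Markov chain are therefore matrix valued, and one has to rule out additional slow modes.

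The new ingredients are the following.
\begin{itemize}
\item[(i)] We use a commutator form on matrix valued functions. It satisfies a Riccati inequality in which the non-reversible part has the favourable sign, see \eqref{riccati}.
\item[(ii)] A local algebraic argument shows that only the scalar mode is slow (Lemma \ref{lem:cell}).
\item[(iii)] Bad regions are removed by a procedure that needs no symmetry, no monotonicity and no Wegner estimate (Section \ref{sec:remove}).
\item[(iv)] An isoperimetric argument patches finite volume estimates together (Lemma \ref{lem:patch}). The probabilistic part then becomes a multi-scale analysis of the familiar type \cite{FS,DK}.
\end{itemize}

\section{Model and Statement of Results}

Let $d\ge3$. We orient the edges $e=(x,y)$ of $\Z^d$ in the positive coordinate directions. Let $\theta_e$ be independent centred Gaussian variables with variance $\lambda^2$, and define on $\ell^2(\Z^d)$
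\be\label{H}
H=\sum_{e=(x,y)}\Big(e^{i\theta_e}|x\rangle\langle y|+e^{-i\theta_e}|y\rangle\langle x|\Big),\qquad \cR(z)=(H-z)^{-1}.
\ee
Then $2d-H$ is the magnetic Laplacian. The magnetic field is the flux of $\theta$ through the plaquettes. It is a stationary Gaussian field with mean zero and finite range correlations. For $\lambda=0$ the spectrum of $H$ is $[-2d,2d]$. We set $\alpha=10^{-4}$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $I\subset(-2d,2d)\setminus\{0\}$ be compact. There exist $\lambda_0>0$ and $C$ such that for every $0<\lambda\le\lambda_0$ and Lebesgue almost every $E\in I$
\be\label{main}
\bP\big\{0<\im \cR_{00}(E+i0)<\infty\big\}\ge1-C\lambda^{2\alpha}.
\ee
Almost surely, the absolutely continuous part of $H$ has a non-zero spectral projection on every Borel subset of $I$ of positive Lebesgue measure. In particular, every interval of positive length contained in $I$ belongs to $\sigma_{\rm ac}(H)$.
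\end{theorem}

\begin{remark}
We do not prove that singular spectrum is absent from $I$, and we make no statement about the band edges. The energy $0$ is excluded because $H$ anticommutes with $(-1)^{x_1+\dots+x_d}$, which produces a second slow mode there.
\end{remark}

We fix $E\in I$. Constants $C,c>0$ depend only on $d$ and $I$. A large integer $M$, depending only on $d$, governs the growth of the scales, and $C_M,c_M$ may depend on it. The threshold $\lambda_0$ is chosen last. We write $\Lambda(x,L)=\{y:|y-x|_\infty\le L\}$ and $\im X=(X-X^*)/2i$. For a $2\times2$ matrix, $|X|$ is the Hilbert--Schmidt norm.

The paper is organized as follows. Section \ref{sec:damped} contains the deterministic tools. In Section \ref{sec:flow} we lower the damping from $s$ to $s^M$ in a region where no exceptional event has occurred. Section \ref{sec:remove} shows how to insert the true disorder into a small exceptional region. In Section \ref{sec:msa} we combine the two operations and prove Theorem \ref{thm:main}. The appendices contain the initial scale estimate and the decay estimate.

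\section{Damped Operators}\label{sec:damped}

\subsection{Definitions}

For $z\in(2\Z)^d$, the \emph{cell} with centre $z$ consists of the edges of the two cubes $z+\{0,1\}^d$ and $z-\{0,1\}^d$. The cells partition the edges. The position of an edge is the centre of its cell. Two cells are adjacent if they share a vertex. A \emph{corner} is the vertex set of two perpendicular edges with a common endpoint.

Let $\cK=\bigoplus_e\C^2$, where the summand $e$ consists of the functions on the endpoints of $e$. Let $P_e$ and $P_A$ be the coordinate projections for an edge and a set of edges. Let $\iota:\cK\to\ell^2(\Z^d)$ be the sum of the inclusions. A $2\times 2$ matrix attached to $e$ acts on either space.

\begin{definition}
A \emph{damped operator at level $s\in(0,\lambda^2]$} is an operator $\cH=-E+\sum_e\cH_e$ on $\ell^2(\Z^d)$ with the following properties. Each $\cH_e$ has norm at most $3$, off-diagonal entries of modulus at least $1/2$, and $\Gamma_e:=-\im\cH_e\ge0$. Call a cell \emph{damped} if $\Gamma_e\ge c_0s$ on all its edges, and \emph{bare} otherwise. There are finitely many bare cells, and each connected cluster of them has at most $s^{-2}$ cells.
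\end{definition}

The constant $c_0$ is fixed in Lemma \ref{lem:free}. By Lemma \ref{lem:ct}, $\cH$ is invertible. We put $G=\iota^*\cH^{-1}\iota$, with blocks $G_{ab}$ indexed by edges, and $\Gamma=\bigoplus_e\Gamma_e$. The Ward identity and its standard consequence are
\be\label{ward}
G\Gamma G^*=G^*\Gamma G=\im G,\qquad \|\Gamma^{1/2}G\Gamma^{1/2}\|\le1.
\ee
A quantity is \emph{negligible} if it is $O(s^p)$ for every $p$. By Lemma \ref{lem:ct}, $G$ is negligible between damped edges at distance greater than $R:=s^{-4}$.

Let $B_e$ be independent Brownian motions with $\theta_e=B_e(\lambda^2)$. For $0\le s\le\lambda^2$ set
\[
H_e(s)=e^{-s/2}\big(e^{iB_e(\lambda^2-s)}|x\rangle\langle y|+{\rm h.c.}\big),\qquad
J_e(s)=ie^{iB_e(\lambda^2-s)}|x\rangle\langle y|+{\rm h.c.}
\]
Thus $s$ is the variance that has not yet been revealed, and $H=\sum_eH_e(0)$. As $s$ decreases, $dH_e=e^{-s/2}J_e\,dB_e$. Let $G^0$ be the translation invariant Green function of Lemma \ref{lem:free}.

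\begin{definition}
A \emph{system at level $s$} is a damped operator together with a union $A$ of cells, called \emph{active}, such that $|A|\le s^{-C_M}$ and
\[
\cH_e=H_e(s)-s\sigma_e\qquad(e\in A).
\]
With $J_e=J_e(s)$, we require that the \emph{mismatch} $\max_{e\in A}|\sigma_e-J_eG_{ee}J_e|$ and the \emph{deviation} $\max_{a,b\in A}|G_{ab}-G^0_{ab}|$ are at most $\e_*:=c_0/10$. The system is \emph{self-consistent} if its mismatch vanishes.
\end{definition}

By Lemma \ref{lem:free}, $\im\cH^{-1}\ge c_0$ on the corners of active cells, and $\gamma_e:=\im\sigma_e$ satisfies $c_0\le\gamma_e\le C$. For functions on $A$ we use the norms
\[
\|u\|_p^p=s\sum_{e\in A}|u_e|^p .
\]
Put $g_{ab}=|G_{ab}|+|G_{ba}|$. By the bound on the deviation and \eqref{ward}, for $a,b\in A$,
\be\label{basic}
g_{ab}\le C,\qquad\|g_{a\cdot}\|_2\le C,\qquad\|sP_AGP_A\|\le C.
\ee
A family $f=(f_e)_{e\in A}$ of $2\times2$ matrices is regarded as a block diagonal operator on $\cK$ that vanishes outside $A$. Set $(Kf)_e=s(GfG)_{ee}$ and $(\cJ f)_e=\tilde f_e=J_ef_eJ_e$. A system is \emph{$\kappa$-flat} if
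\[
\|G_{a\cdot}\|_4\le\kappa,\quad\|G_{\cdot a}\|_4\le\kappa\quad(a\in A),\qquad\|K\|_{2\to2}\le\kappa^{1/4}.
\]
Flatness and self-consistency persist if we shrink $A$ without changing $\cH$.

\subsection{The Energy Form}

For operators on $\cK$ let $\langle Y,Y'\rangle_\Gamma=\Tr(Y^*\Gamma Y'\Gamma)$. With $\rho_e=J_e\gamma_eJ_e$ we define
\[
Z(f)=fG-G\tilde f,\qquad\cE(f)=\tfrac12\|Z(f)\|_\Gamma^2,\qquad
\langle f',f\rangle=s\sum_{e\in A}\Tr\big((f'_e)^*\gamma_ef_e\rho_e\big).
\]
The norm $\|f\|$ of this scalar product is comparable to $\|f\|_2$. By \eqref{ward}, $\cE(f)=\langle f,\mathsf Ef\rangle$ with $0\le\mathsf E\le C$. For a real scalar function $h$,
\be\label{scalar}
\cE(h)=\frac12\sum_{a,b}c_{ab}|h_a-h_b|^2=\sum_a\Tr(\Gamma_a\im G_{aa})h_a^2-\sum_{a,b}c_{ab}h_ah_b,
\ee
where $c_{ab}=|\Gamma_a^{1/2}G_{ab}\Gamma_b^{1/2}|^2$ and the sums run over all edges. The first equality also holds for complex $h$. We split $f=f^0+f^\perp$ with $f_e^0=\frac12\Tr f_e$.

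\begin{lemma}\label{lem:cell}
In every system, $\|f^\perp\|_2^2+\cE(f^0)\le C\cE(f)$. This holds for any choice of off-diagonal Hermitian unitaries $J_e$ in the definition of $\cE$.
\end{lemma}

\begin{proof}
Fix an active cell with centre $z$ and projection $P$. Let $Z=Z(f)$ and $X=\|\Gamma^{1/2}ZP\|_\HS+\|PZ\Gamma^{1/2}\|_\HS$. The sum of $sX^2$ over the cells is at most $C\cE(f)$. So it suffices to show that $f^\perp=O(X)$ on the cell.

Let $e,e'$ be perpendicular edges of the cell that meet at $x$. Let $\xi\in\cK$ be the difference of the copies of $\delta_x$ in $e$ and $e'$. Then $\iota\xi=0$, so $Z\xi=-G\tilde f\xi$. The vector $\iota\tilde f\xi$ is supported on a corner, where $\im\cH^{-1}\ge c_0$. Hence \eqref{ward} gives $\iota\tilde f\xi=O(X)$. Every edge of the cell has such a partner at both endpoints. Therefore $\tilde f$ is, up to $O(X)$, multiplication by a function $\tilde u$ on the vertices of the cell. The same argument for $Z^*$ shows that $f$ is, up to $O(X)$, multiplication by a function $u$.

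Conjugation by $J_e$ exchanges the diagonal entries, so $u(x)=\tilde u(y)+O(X)$ whenever $x,y$ are joined by an edge of the cell. Since the cell is connected, we may take $u=p$, $\tilde u=p'$ on its even vertices and $u=p'$, $\tilde u=p$ on its odd vertices.

The cell contains all edges at $z$. Choose a bounded $\xi=P\xi$ with $\iota\xi=\cH\delta_z$. Then $\iota\tilde f\xi=p\,\cH\delta_z+(p'-p)\cH(z,z)\delta_z+O(X)$, and so
\[
\Gamma^{1/2}Z\xi=\Gamma^{1/2}(f-p)\iota^*\delta_z-(p'-p)\cH(z,z)\,\Gamma^{1/2}\iota^*\cH^{-1}\delta_z+O(X).
\]
The left side and the first term on the right are $O(X)$. Moreover $\cH(z,z)=-E+O(s)$ is bounded away from zero, and $\|\Gamma^{1/2}\iota^*\cH^{-1}\delta_z\|^2\ge c_0$. Thus $p'-p=O(X)$.
\end{proof}

\subsection{Restoring Self-consistency}

\begin{lemma}\label{lem:reset}
Suppose a system has $\|K\|\le s^{c_M}$ and mismatch at most $\mu\le s^{c_M}$. Then it can be made self-consistent by changing each $\sigma_e$ by at most $C_M\mu$. The active blocks of $G$, its rows and columns in $\|\cdot\|_2$ and $\|\cdot\|_4$, and $K$ change by at most $C_M\mu$. The form $\cE$ changes by a factor $1+O(C_M\mu)$, even if the $J_e$ in its definition are also changed by $O(\mu)$.
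\end{lemma}

\begin{proof}
Replace $\sigma$ by $\sigma+\xi$. For $\|\xi\|_\infty\le c$ the new Green function $G'=G+sG\xi G'$ is given by a convergent Neumann series. By \eqref{basic} its blocks, and its rows and columns in $\|\cdot\|_2$, change by $O(\|\xi\|_\infty)$. The same follows for $\|\cdot\|_4$, and for $K$ by Schur's test. We have to solve
\[
(1-\cJ K)\xi=(J_eG_{ee}J_e-\sigma_e)_{e\in A}+O(\|\xi\|_\infty^2),
\]
where the remainder is analytic in $\xi$. Now $\|(\cJ K)^j\|_{\infty\to\infty}\le\min(C^j,|A|^{1/2}\|K\|^j)$, so $\|(1-\cJ K)^{-1}\|_{\infty\to\infty}\le C_M$. The contraction principle gives the solution.

For scalar $h$ we have $[h,G']=(1-sG\xi)^{-1}[h,G](1-s\xi G)^{-1}$. So $Z(f^0)$ changes by $O(C_M\mu)\|Z(f^0)\|_\Gamma$. By \eqref{ward}, $Z(f^\perp)$ changes by $O(C_M\mu)\|f^\perp\|_2$. Finally $\Gamma$ changes by a factor $1+O(C_M\mu)$. The claim about $\cE$ follows from Lemma \ref{lem:cell}.
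\end{proof}

\section{Lowering the Damping}\label{sec:flow}

In this section and the next, the starting system is given, and the future increments of $B_e$, $e\in A$, are independent of it. An event holds \emph{with high probability} (w.h.p.) if its complement has negligible probability. We write $X\prec Y$ if $X\le s^{-\epsilon}Y$ w.h.p.\ for each $\epsilon>0$.

We use two standard bounds for a martingale $X(t)=\int_0^t\sum_aX_a\,dB_a$, $t\le T$. If it is Hilbert space valued with quadratic variation at most $Y^2$, then $\sup_t\|X(t)\|\prec Y$ by the Burkholder--Davis--Gundy inequality. The same bound holds in operator norm, in dimension polynomial in $1/s$, provided that
\be\label{mart}
T\sum_a(X_a^*X_a+X_aX_a^*)\le Y^2.
\ee
Indeed, by dilation we may assume that $X$ is Hermitian. It\^o's formula gives $\frac d{dt}\bE\Tr X^{2p}\le p(2p-1)T^{-1}Y^2\,\bE\Tr X^{2p-2}$, and one applies Doob's inequality.

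\subsection{One Step}

\begin{lemma}\label{lem:var}
In a $\kappa$-flat system let $X$ be one of $G\Gamma Y$, $G^*\Gamma Y$, $Y\Gamma G$, $Y\Gamma G^*$. Put $u^a_e=g_{ea}(|X_{ea}|+|X_{ae}|)$. Then
\[
s\sum_{a\in A}\|u^a\|_2^2\le C\kappa^2\|Y\|_\Gamma^2,\qquad s\sum_{a\in A}\|u^a\|_1^2\le C\|Y\|_\Gamma^2.
\]
\end{lemma}

\begin{proof}
By \eqref{ward}, $s^2\sum_{a,b\in A}|X_{ab}|^2\le C\|Y\|_\Gamma^2$. With \eqref{basic} this gives the second bound. Also $|X_{ab}|\le C(y_a+y_b)$, where $y_a=\|\Gamma^{1/2}YP_a\|_\HS+\|P_aY\Gamma^{1/2}\|_\HS$ satisfies $\|y\|_2\le C\|Y\|_\Gamma$. Hence
\[
s^2\sum_{a,b} g_{ab}^2|X_{ab}|^2\le C\|Y\|_\Gamma\Big(s^2\sum_{a,b} g_{ab}^4(y_a^2+y_b^2)\Big)^{1/2}\le C\kappa^2\|Y\|_\Gamma^2.\qedhere
\]
\end{proof}

Flatness will improve because of the following Nash type inequality, required for all matrix valued $u$ and $f$:
\be\tag{N$_\beta$}
|\langle u,f\rangle|^2\le\big((1+\beta)\|u\|^2+Cs^{1/5}\|u\|_1^2\big)\,\cE(f).
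\ee

\begin{lemma}\label{lem:step}
Let a self-consistent $\kappa$-flat system at level $s$ have deviation at most $3\e_*/4$ and satisfy {\rm(N$_\beta$)} with $\beta\le C$. Suppose $s^{1/40}\le\kappa\le\delta^4$ and $\delta\le s^{c_M}$. Then w.h.p.\ there is a self-consistent system at level $(1-\delta)s$, with the same $A$ and the same non-active terms, such that
\begin{itemize}
\item[\rm(i)] the active $G_{ab}$, $\sigma_e$ and $J_e$ have changed by at most $C_M\kappa^{3/2}$;
\item[\rm(ii)] it is $\kappa(1-\delta/8+C\beta\delta)$-flat;
\item[\rm(iii)] for every $f$ there is an $\hat f$ with $\cE(\hat f)+\delta^{-1}\|f-\hat f\|^2\le(1+C\delta^{3/2})\cE'(f)$, where $\cE'$ is the new form.
\end{itemize}
\end{lemma}

\begin{proof}
For $0\le t\le\delta s$ replace $s$ by $s-t$ in the active terms, keeping $\sigma_e$ fixed. In the definition of $\cE_t$ we also keep $J_e$ fixed. With $J_a^t=e^{-(s-t)/2}J_a(s-t)$, It\^o's formula reads
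\be\label{ito}
dG=-\sum_aGJ_a^tG\,dB_a+G\nu G\,dt,\qquad\nu_a=J_a^tG_{aa}J_a^t-\sigma_a.
\ee
Put $\mu=\kappa^{3/2}$. We stop as soon as one of the following fails: all active $G_{ab}$ and $J_a^t$ are within $\mu$ of $G_{ab}(0)$ and $J_a$; the system is $2\kappa$-flat; $|\cE_t-\cE_0|\le\delta^{1/2}\cE_0$. Until then $|\nu_a|\le C\mu$. We show that w.h.p.\ the process is not stopped.

\step1 \emph{The blocks.} By Cauchy--Schwarz, $G_{ab}$ has quadratic variation at most $C\kappa^4$ and total drift at most $C\delta\mu$. So w.h.p.\ it moves by less than $\mu/2$. Clearly $|J_a^t-J_a|\prec s^{1/2}$.

\step2 \emph{The operator $K$.} The drift of $\frac s{s-t}K_t$ has two parts. The cross variation of the two Green functions has norm at most $C\|K_t\|^2/s$. The terms with $\nu$ have norm at most $C\mu/s$ by Schur's test. The coefficient of $dB_a$ maps $f$ to
\[
-G_{ea}J_a^t(sGfG)_{ae}-(sGfG)_{ea}J_a^tG_{ae}.
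\]
Here $sGfG=G\Gamma Y$ with $\|Y\|_\Gamma\le C\|f\|_2$, and the adjoint map has the same form with $G^*$. By Lemma \ref{lem:var} and \eqref{mart}, the martingale part has norm $\prec\kappa$. Since $\kappa^{1/4}\le\delta$, w.h.p.
\be\label{Kbound}
\|K_t\|\le(1-t/s)(1+C\delta^2)\kappa^{1/4}.
\ee

\step3 \emph{The drift of $\cE$.} For $Z=Z(f)$ we have
\begin{gather*}
dZ=-\sum_aN_a\,dB_a+\big(Z\nu G+G\nu Z+G(\tilde f\nu-\nu f)G\big)dt,\\
N_a=fGJ_a^tG-GJ_a^tG\tilde f=ZJ_a^tG+GJ_a^tZ+G(\tilde fJ_a^t-J_a^tf)G.
\end{gather*}
The blocks of $\tilde f\nu-\nu f$ and $\tilde fJ_a^t-J_a^tf$ are $O(\mu|f_a^\perp|)$. By \eqref{ward} and Lemma \ref{lem:cell}, we may therefore omit the $dt$ term and replace $N_a$ by $ZJ_aG+GJ_aZ$, at the cost of $O(\mu\cE(f)/s)$ in the drift of $\cE_t(f)$.

By \eqref{ward}, $\|ZJ_aG\|_\Gamma^2=\Tr(Z^*\Gamma ZJ_a\im G_{aa}J_a)$, and similarly for $GJ_aZ$. Since $J_a\im G_{aa}J_a=\gamma_a+O(\mu)$ and $\dot\Gamma=-\gamma$, these terms cancel the derivative of $\Gamma$, up to the same error. Only the cross term remains. Define $u$ and $v$ by
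\[
u_a\rho_a=(Z\Gamma G^*)_{aa},\qquad\gamma_av_a=-J_a(G^*\Gamma Z)_{aa}J_a.
\]
Then $\|u\|^2+\|v\|^2\le C\cE(f)$. Cyclicity of the trace gives
\[
\langle ZJ_aG,GJ_aZ\rangle_\Gamma=-\Tr(v_a^*\gamma_au_a\rho_a),\qquad\langle Z(f'),Z\rangle_\Gamma=\langle f',u+v\rangle_t.
\]
The second identity says that $\mathsf E_tf=(u+v)/2$. Hence the drift of $\cE_t(f)$ equals
\be\label{riccati}
\frac1{s-t}\Big(-\|\mathsf E_tf\|_t^2+\frac14\|u-v\|_t^2+O(\mu\cE(f))\Big).
\ee
The second term measures the failure of reversibility, and it is non-negative. The integrated drift is $O(\delta\cE_0(f))$. Before the stopping time $\|(\mathsf E_t-\mathsf E_0)f\|^2\le C\delta\cE_0(f)$. So at $t=\delta s$ the integrated drift is at least $-\delta\|\mathsf E_0f\|^2-C\delta^{3/2}\cE_0(f)$.

\step4 \emph{The martingale part of $\cE$.} The coefficient of $dB_a$ is the Hermitian form
\[
\ell_a(f',f)=-\tfrac12\langle N_a(f'),Z(f)\rangle_\Gamma-\tfrac12\langle Z(f'),N_a(f)\rangle_\Gamma.
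\]
Write it as $\langle f',w^a\rangle$. Then $|w_e^a|$ is bounded by $C$ times the sum of the moduli of
\[
(Z\Gamma G^*)_{ea}J_a^t(G^*)_{ae},\quad(G^*)_{ea}J_a^t(G^*\Gamma Z)_{ae},\quad(N_a\Gamma G^*)_{ee},\quad(G^*\Gamma N_a)_{ee}.
\]
The first two are of the type in Lemma \ref{lem:var}, with $Y=Z$. The third equals
\[
G_{ea}J_a^t\big(G\Gamma[G^*,f^0]\big)_{ae}+f_e^\perp G_{ea}J_a^t(G\Gamma G^*)_{ae}-G_{ea}J_a^t(G\tilde f^\perp\Gamma G^*)_{ae}.
\]
These terms are of the same type, with $Y=[G^*,f^0]$, $G^*|f^\perp|$ and $G\tilde f^\perp$. The fourth is treated like the third. In every case $\|Y\|_\Gamma^2\le C\cE(f)$ by Lemma \ref{lem:cell}. So Lemma \ref{lem:var} and (N$_\beta$) give
\[
s\sum_a\sup_{\cE_0(f')\le1}|\ell_a(f',f)|^2\le C(\kappa^2+s^{1/5})\cE_0(f).
\]
Apply \eqref{mart} in the Hilbert space with norm $\cE_0^{1/2}$. The martingale part has norm $\prec\kappa\le\delta^4$. Together with Step 3, w.h.p.\ $|\cE_t-\cE_0|\le C\delta\cE_0$, and for all $f$
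\be\label{Elower}
\cE_{\delta s}(f)\ge\cE_0(f)-\delta\|\mathsf E_0f\|^2-C\delta^{3/2}\cE_0(f).
\ee

\step5 \emph{The fourth powers.} Fix $e\in A$ and let $F=s\sum_{b\in A}|G_{eb}|^4$ and $h_b=|G_{eb}|^2$. Columns are treated in the same way. Since $\|(G\nu G)_{e\cdot}\|_4\le C\mu/s$, the drift of $F$ is at most
\[
\frac Cs\Big(\sum_{a,b\in A}c_{ab}h_ah_b+\kappa^3\mu\Big).
\]
As $\|h\|_1\le C$, inequality (N$_\beta$) with $u=f=h$ gives $\cE_0(h)\ge(1-\beta)\|h\|^2-Cs^{1/5}$. So by \eqref{scalar},
\[
\sum_{a,b\in A}c_{ab}h_ah_b\le(1+C\delta^{1/2})\|h\|^2-\cE_0(h)\le C(\beta+\delta^{1/2})\kappa^4+Cs^{1/5}.
\]

The coefficient of $dB_a$ in $dF$ is at most $Cg_{ea}|w_a|$, where $w_a=s\sum_bG_{ab}h_b(G_{eb})^*$. The operator $sP_AGP_A$ has norm $O(\kappa)$ from $\|\cdot\|_1$ to $\|\cdot\|_4$ and from $\|\cdot\|_{4/3}$ to $\|\cdot\|_\infty$, and norm $O(1)$ in $\|\cdot\|_2$. By the Riesz--Thorin theorem its norm from $\|\cdot\|_{4/3}$ to $\|\cdot\|_4$ is $O(\kappa^{2/3})$. Thus $\|w\|_4\le C\kappa^{11/3}$, and the quadratic variation of $F$ is at most $C\kappa^{28/3}$. So w.h.p.\ the martingale part is less than $\kappa^{9/2}\le\delta^2\kappa^4$. Using $s^{1/5}\le\kappa^8$, we get
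\be\label{Fbound}
(s-t)\sum_{b\in A}|G_{eb}|^4\le(1-t/s)\big(1+C\beta\delta+C\delta^{3/2}\big)\kappa^4.
\ee

Steps 1--5 show that w.h.p.\ the process is not stopped. At the final time we update $J_e$ and apply Lemma \ref{lem:reset}. This gives (i). Since $\mu\le\delta^2\kappa$, (ii) follows from \eqref{Kbound} and \eqref{Fbound}. For $\hat f=f-\delta\mathsf E_0f$ the left side of (iii) is $\cE_0(f)-\delta\|\mathsf E_0f\|^2+O(\delta^2\cE_0(f))$. So (iii) follows from \eqref{Elower}.
\end{proof}

\subsection{Iteration}

Let $r=r(s)=2\lceil s^{-2/5}\rceil$. The \emph{$r$-cubes} are the sets $r(z+[0,1)^d)$, $z\in\Z^d$. For scalar $h$ put
\[
W_{s,A}(h)=s\sum_Q\min_{p\in\C}\sum_{e\in A\cap Q}|h_e-p|^2,
\]
where $Q$ runs over the overlapping cubes $r(z+[0,2)^d)$.

\begin{proposition}\label{prop:flow}
Let $s'=s^M$. Consider a self-consistent $Cs^\alpha$-flat system at level $s$ with deviation at most $\e_*/2$. Suppose that for all $S\subset A$ and all scalar $h$
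\be\label{iso}
\cE(\one_S)\ge cs\min\big(|S|,\,r|S|^{1-1/d}\big),\qquad W_{s',A}(h)\le\cE(h).
\ee
Then w.h.p.\ there is a self-consistent $(s')^{1/50}$-flat system at level $s'$ with the same $A$ and the same non-active terms. Its deviation is larger by at most $s^\alpha$, it satisfies {\rm(N$_1$)}, and $W_{s',A}(h)\le C_1\cE'(h)$. The constant $C_1$ does not depend on the constants in the hypotheses.
\end{proposition}

\begin{proof}
We first draw a consequence from \eqref{iso}. Let $N\ge r^d$. Cheeger's inequality, that is, the coarea formula for $h^2$ followed by Cauchy--Schwarz, gives $\cE(h)\ge csr^2N^{-2/d}\sum h_e^2$ for $h\ge0$ supported on at most $2N$ edges. For general $h$ let $h^*_N$ be the $N$-th largest value of $|h|$. Applying the inequality to $(|h|-h_{2N}^*)_+$ we find
\[
N(h_N^*-h_{2N}^*)^2\le C(sr^2)^{-1}N^{2/d}\cE(h).
\]
Since $d\ge3$, these differences can be summed over $N,2N,4N,\dots$. Truncation at height $h_N^*$ therefore gives $h=h'+h''$ with
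\be\label{split}
\sum_e|h_e'|^2\le C(sr^2)^{-1}N^{2/d}\cE(h),\qquad\|h''\|_\infty^2\le C(sr^2)^{-1}N^{2/d-1}\cE(h).
\ee

Choose $\delta\in[s^{\alpha/5},2s^{\alpha/5}]$ so that $s'$ is one of the levels $t_j=(1-\delta)^js$. It is reached after at most $C_M\delta^{-1}\log(1/s)$ steps. We apply Lemma \ref{lem:step} repeatedly. Suppose that $j$ steps have succeeded, with flatness parameters $\kappa_i\le Cs^\alpha$. By (i), the blocks and the matrices $\gamma_e,\rho_e$ have moved by less than $s^\alpha$. We chain (iii) and use Cauchy--Schwarz together with $\sum_{i<j}\delta t_j/t_i\le1$. For every $f$ this gives an $\hat f$ with
\be\label{chain}
\cE(\hat f)+\|f-\hat f\|_j^2\le(1+\delta^{1/4})\cE_j(f).
\ee
Here the index $j$ refers to the system at level $t_j$.

Apply Lemma \ref{lem:cell} to $\hat f$, and then \eqref{split} with $N=r(t_j)^d$ to $\hat f^0$. We get $\hat f=f'+f''$ with
\[
\|f'\|_j^2\le C(t_j/s)^{1/5}\cE(\hat f),\qquad\|f''\|_\infty^2\le Ct_j^{1/5}\cE(\hat f).
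\]
By \eqref{chain} and Cauchy--Schwarz, the system at level $t_j$ satisfies (N$_{\beta_j}$) with $\beta_j=C(t_j/s)^{1/5}+\delta^{1/4}$. So the next step can be made, and we may take
\[
\kappa_{j+1}=\max\big(\kappa_j(1-\delta/8+C\beta_j\delta),\ t_{j+1}^{1/40}\big).
\]
Since $\sum_j\beta_j\delta\le C$, we have $\kappa_j\le C\max(s^\alpha(t_j/s)^{1/8},t_j^{1/40})$. This closes the induction and gives the asserted flatness.

Finally take $f=h$ in \eqref{chain} at the last level. By \eqref{iso} and Lemma \ref{lem:cell},
\[
W_{s',A}(h)\le2W_{s',A}(h-\hat f^0)+2W_{s',A}(\hat f^0)\le C_1\cE'(h).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:speed}
We may run the Brownian motions faster by the factor $s/(s-s')$, so that the final active terms are $H_e(0)-s'\sigma_e$. Indeed, the proof used only that $J_a^t$ is Hermitian and stays within $\mu$ of $J_a$, and $s'/s$ is much smaller than $\mu$ at every step.
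\end{remark}

\section{Removal of a Bad Region}\label{sec:remove}

During the iteration above, a bad region will be kept damped and non-active. We now replace its damping by the true disorder. This may create resonances, and some nearby active cells have to be given up. In this section $n=s^{-21d/M}$. The exponents in $n^C$ are absolute, and $M$ is so large that all these factors are less than $s^{-\alpha}$.

\begin{proposition}\label{prop:remove}
Let a self-consistent $s^{1/50}$-flat system at level $s$ satisfy {\rm(N$_1$)}, have deviation at most $\e_*/2$, and have bare clusters of at most $n$ cells. Let $D$ be a union of damped non-active cells with $2|D|\le n$ and $\Gamma_e\ge1/n$ on $D$. Let the values $H_e(0)$, $e\in D$, be given.

There is a procedure with at most $n^2+1$ rounds, each of which selects active cells on the basis of the past and reveals their Brownian motions completely. The union $U$ of the selected cells lies within distance $s^{-5}$ of $D$, and $|U|\le s^{-11/10}$. W.h.p.\ the procedure yields a self-consistent $s^\alpha$-flat system with active set $A\setminus U$, with $\cH_e=H_e(0)$ on $D\cup U$, and with the other non-active terms unchanged. Its deviation is larger by at most $s^\alpha$, and $\cE'(h)\ge\frac12\cE(h)$ for scalar $h$ on $A\setminus U$.
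\end{proposition}

Let $\bar G$ be the Green function at the start. Put $\eta_1=s^{1/50}$ and $\eta_2=\eta_1^{1/5}$. To \emph{close} a union $U$ of active cells means to replace $s$ by $s-t$, $0\le t\le s$, in the terms of $U$ only. At the end these terms equal $H_e(0)$. All bare clusters occurring below have at most $Cn(n+s^{-11/10})\le s^{-2}$ cells, so we stay in the class of damped operators. Write $\|w\|_U^2=s\sum_{a\in U}|w_a|^2$.

\begin{lemma}\label{lem:close}
Let $\eta\in\{\eta_1,\eta_2\}$. Consider a system with active set $A'\subset A$ and the original $\sigma_e$, and suppose $|G_{ab}-\bar G_{ab}|\le\eta$ on $A'$. Close a set $U\subset A'$ with $s|U|\le\eta^{-1/2}$, and let $\Gamma'$ be the final damping. Then w.h.p.\ the blocks on $A'$ move by at most $\eta^{3/2}$, and $\|g_{e\cdot}\|_U^2\le C\eta^{3/2}$ for $e\in A'$.

Moreover, fix $\phi\in\cK$, let $w=G\phi$ or $w=G^*\phi$, and put $\Delta=w(t)-w(0)$. Uniformly in $t$ and $e\in A'$,
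\begin{gather}
\|\Delta\|_U\prec\eta^{3/4}\|w(0)\|_U,\qquad\|(\Gamma')^{1/2}\Delta\|\prec\|w(0)\|_U,\label{cl1}\\
|\Delta_e|\prec\|g_{e\cdot}(0)\,w(0)\|_U+\eta^{3/4}\|w(0)\|_U.\label{cl2}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{ito} holds with $a$ restricted to $U$. Stop when a block on $A'$ or some $J_a^t$ has moved by $\eta$. Until then $|\nu_a|\le C\eta$, and the flatness of $\bar G$ gives
\[
\|g_{e\cdot}\|_U^2\le C\eta^{3/2},\qquad s\sum_{a\in U}g_{ea}^4\le C\eta^{7/2},\qquad\|sP_UGP_U\|_\HS\le C.
\]
So a block has quadratic variation $O(\eta^{7/2})$ and total drift $O(\eta^{5/2})$. This proves the first assertions.

For $w=G\phi$ we have $dw=-\sum_{a\in U}GJ_a^tw\,dB_a+G\nu w\,dt$, and the adjoint case is the same. Stop also when $\|w\|_U$ exceeds $2y$, where $y=\|w(0)\|_U$. In the norm $\|\cdot\|_U$ the quadratic variation is $O(\eta^{3/2}y^2)$. In the norm $\|(\Gamma')^{1/2}\cdot\|$ it is $O(y^2)$, by \eqref{ward} and $\Gamma'\le\Gamma(t)$. In both norms the total drift is $O(\eta y)$. This proves \eqref{cl1}. Finally, $w_e$ has total drift $O(\eta y)$ and quadratic variation at most
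\[
C\sup_t\|g_{e\cdot}w\|_U^2\le C\Big(\|g_{e\cdot}(0)w(0)\|_U^2+\eta^2y^2+\sup_t\|\Delta\|_U^2\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remove}]
A \emph{source} is a vector $\phi\in P_D\cK$. For the current Green function set
\[
q(\psi,\phi)=\langle\psi,\im G\,\phi\rangle,\qquad\omega_e^\phi=|(G\phi)_e|+|(G^*\phi)_e|.
\]
By \eqref{ward}, $\|\omega^\phi\|_2^2\le Cq(\phi,\phi)$.

\step1 \emph{Spreading sources.} Suppose that the hypotheses of Lemma \ref{lem:close} on the system hold, and let $\vt=\eta^{1/5}$. Given at most $n$ sources with $q(\phi,\phi)\le n$, let $u=\sum_\phi(\omega^\phi)^2$. Select the active cells that contain an edge with
\[
u_e+s\sum_{a\in A'}g_{ea}^2u_a>\vt^2,
\]
and close them. By \eqref{basic} and Markov's inequality, the selected set satisfies $s|U|\le Cn^2\vt^{-2}\le\eta^{-1/2}$. By \eqref{cl2}, w.h.p.\ afterwards
\be\label{spread}
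\omega_e^\phi\le n\vt\qquad\text{for the given sources and all remaining active }e.
\ee

The selected cells lie within $5R$ of $D$. To see this, let $\psi=\cH^{-1}\iota\phi$. Take an adapted cutoff $\chi$ (Appendix \ref{app:ct}) that vanishes within distance $R$ of $D$ and equals $1$ beyond distance $2R$. Then $\chi\psi=\cH^{-1}[\cH,\chi]\psi$. The commutator lives on damped edges, so $\|[\cH,\chi]\psi\|^2\le Cn/s$. By Lemma \ref{lem:ct}, $G\phi$ is negligible on active edges beyond distance $4R$. The same holds for $G^*\phi$.

\step2 \emph{Removing the damping on $D$.} By \eqref{ward}, $\|P_DGP_D\|\le n$. Apply Step 1 with $\eta=\eta_1$ to an orthonormal basis of $P_D\cK$. Afterwards $g_{eb}\le Cn\eta_2$ for active $e$ and $b\in D$.

Now replace $\cH_e$ by $H_e(0)+\tau$ on $D$, and call the Green function $G^\tau$. For $\im\tau<0$ we have $\im G^\tau\ge0$ and $\|P_DG^\tau P_D\|\le|\im\tau|^{-1}$. So for a unit source $\phi$, the function $\langle\phi,G^\tau\phi\rangle$ is the Stieltjes transform, at $-\tau$, of a measure of mass at most one. By the weak $L^1$ inequality for such transforms, polarization and a union bound, there is a $\tau\in[0,1]$ with $\|P_DG^\tau P_D\|\le Cn^3$. We fix this $\tau$.

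If $X$ is the change of the terms on $D$, then
\be\label{Tmatrix}
G^\tau-G=-G(X-XG^\tau X)G.
\ee
So the active blocks change by at most $n^C\eta_2^2$. They are now within $\eta_2/2$ of $\bar G$, and $\Gamma$ vanishes on $D$.

\step3 \emph{Spreading all normalized sources.} From now on $\eta=\eta_2$ and $\vt=\eta_2^{1/5}$. We want to arrange that
\be\label{allspread}
\omega_e^\phi\le n^C\vt\,q(\phi,\phi)^{1/2}\qquad\text{for all sources }\phi\text{ and all active }e.
\ee
This does not follow from Step 1, because closing may make $q$ much smaller. We build a list $\phi_1,\phi_2,\dots$ of sources, which is empty at first. In each round choose a source $\phi$ with $q(\phi,\phi)=1$ that is $q$-orthogonal to the list, and apply Step 1 to it. If afterwards $q(\phi,\phi)\ge1/2$, normalize $\phi$ with respect to $q$ and add it to the list. If no such source can be chosen, stop.

We claim that a round lengthens the list with conditional probability at least $c$. Let $q_t=q(\phi,\phi)\ge0$ during the closing, stopped as in the proof of Lemma \ref{lem:close} for both $G\phi$ and $G^*\phi$. Its total drift is $O(\eta)$. With $w=G\phi$, the coefficient of $dB_a$ is
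\[
-\im\langle G^*\phi,J_a^tw\rangle=\im\langle(G-G^*)\phi,J_a^tw\rangle=O(q_t^{1/2}|w_a|),
\]
by Cauchy--Schwarz for the positive operator $\im G$. Since $\|w\|_U\le C$, we get $\bE q_t=1+O(\eta)$ and $\bE q_t^2\le C$. The Paley--Zygmund inequality proves the claim.

In $n^2$ rounds the blocks move by at most $n^2\eta^{3/2}\le\eta/2$, so Step 1 remains applicable. By \eqref{cl2}, a later round increases $\omega^{\phi_i}_e$ by $\prec\eta^{3/4}$. Hence the listed sources keep the bound $\omega_e^{\phi_i}\le3n\vt$.

During one round $q(\psi,\phi)$ has quadratic variation at most $C\sup_t\|\omega^\psi\omega^\phi\|_U^2$ and total drift at most $C\eta\sup_t\|\omega^\psi\|_U\|\omega^\phi\|_U$. If $\psi$ is listed and $\phi$ is listed or is the current source, then $q(\psi,\phi)$ changes by at most $n^C\vt$. So the Gram matrix of the list stays within $n^C\vt$ of the identity, and the list has at most $n$ members. By the claim, w.h.p.\ we stop within $n^2$ rounds.

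At that time every source is a combination of the $\phi_i$ plus a null vector of $q$. For a null vector $\omega^\phi$ vanishes on active edges. This proves \eqref{allspread}.

\step4 \emph{Removing $\tau$.} Set $\tau=0$. This does not change $\Gamma$. Let $Y$ be the resulting change of $\Gamma^{1/2}G\Gamma^{1/2}$. By \eqref{ward}, $\|Y\|\le2$. As in \eqref{Tmatrix}, $Y=\Pi Y\Pi'$, where $\Pi$ and $\Pi'$ project onto the ranges of $\Gamma^{1/2}GP_D$ and $\Gamma^{1/2}G^*P_D$. Their ranks are at most $n$. By \eqref{allspread},
\[
\|P_e\Pi\|^2+\|P_e\Pi'\|^2\le sn^C\vt^2\qquad\text{for active }e.
\]
In particular the active blocks of $G$ change by at most $n^C\vt^2$.

\step5 \emph{The total change.} For any of the above operations let $Y$ be the change of $\Gamma^{1/2}G\Gamma^{1/2}$. For $e$ in the final active set put
\[
m_e=s^{-1}\big(\|P_eY\|_\HS^2+\|YP_e\|_\HS^2\big).
\]
For a closing, \eqref{cl1} gives $m_e\prec\|g_{e\cdot}\|_U^2$. In Step 2, \eqref{Tmatrix} gives $m_e\le n^C\sum_{b\in D}g_{eb}^2$. In Step 4, $m_e\le n^C\vt^2$ and $\|m\|_1\le8n$. Adding up, the total change satisfies
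\[
\|m\|_\infty\le n^C\vt^2\le s^{1/1000},\qquad\|m\|_1\le n^C\eta_1^{-1/2}\le s^{-1/50}.
\]
Thus the active blocks, rows and columns, and hence $K$, have changed by $O(s^{1/2000})$. Lemma \ref{lem:reset} now gives a self-consistent $s^\alpha$-flat system with the stated deviation.

For scalar $h$ we have $\cE(h)=\frac12\|[h,\Gamma^{1/2}G\Gamma^{1/2}]\|_\HS^2$. Before the use of Lemma \ref{lem:reset}, the square root of this quantity has therefore changed by at most $C\|m^{1/2}h\|_2$. Inequality (N$_1$) for the starting system, with $u=mh$ and $f=h$, yields
\[
\|m^{1/2}h\|_2^2\le C\big(\|m\|_\infty+s^{1/5}\|m\|_1\big)\cE(h).
\]
Hence $\cE'(h)\ge\frac12\cE(h)$. If one of the high probability events fails, we end the procedure at once. The bounds on $U$ then hold in every case.
\end{proof}

\section{Multi-scale Analysis}\label{sec:msa}

\subsection{The Induction Hypothesis}

Set
\[
s_0=\lambda^2,\qquad s_{k+1}=s_k^M,\qquad L_k=s_k^{-10},\qquad\e_k=4\sum_{j<k}s_j^\alpha.
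\]
Let $C_*$ be the larger of $2C_1$ and the constant in Lemma \ref{lem:free}. The data at stage $k$ are a random union of cells $A_k$, a random set $\cB_k\subset\Z^d$ of \emph{bad} points, and a system $\cS_x$ at level $s_k$ for every \emph{good} point $x\notin\cB_k$. We require the following.

\begin{itemize}
\item[\bf(H1)] There is a $\sigma$-algebra that determines the data, the $H_e(s_k)$ for $e\in A_k$, and the $H_e(0)$ for $e\notin A_k$. Given this $\sigma$-algebra, the increments of $B_e$, $e\in A_k$, after time $\lambda^2-s_k$ are independent Brownian motions.
\item[\bf(H2)] The data at $x$ depend only on the $B_e$ in $\Lambda(x,L_k^2)$, and $\bP\{x\in\cB_k\}\le L_{k+1}^{-2d}$.
\item[\bf(H3)] For good $x$, the system $\cS_x$ has active set $A_k\cap\Lambda(x,L_k)$, and $\cH_e=H_e(0)$ on the other edges of $\Lambda(x,L_k)$. It is self-consistent and $s_k^\alpha$-flat, with deviation at most $\e_k$. For scalar $h$ supported in $\Lambda(x,L_k/2)$ it satisfies $W_{s_k,A_k}(h)\le C_*\cE(h)$.
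\item[\bf(H4)] For good $x$, in each $r(s_k)$-cube inside $\Lambda(x,L_k)$ a fraction at least $1-\e_k$ of the cells belongs to $A_k$.
\end{itemize}

\begin{proposition}\label{prop:msa}
Such data exist for every $k\ge0$.
\end{proposition}

\subsection{Deterministic Part}

Write $s=s_k$ and $L=L_k$. Let $A\subset A_k$ be a union of cells with $|A|\le s^{-C_M}$, at distance greater than $10L$ from $\cB_k$. Let $\Omega$ be the $5L$-neighbourhood of $A$. We define a damped operator by
\be\label{patched}
\cH_e=\begin{cases}H_e(s)-s\sigma_e,&e\in\Omega\cap A_k,\\ H_e(0),&e\in\Omega\setminus A_k,\\ \left(\begin{smallmatrix}-i&1\\1&-i\end{smallmatrix}\right),&e\notin\Omega,\end{cases}
\ee
where $\sigma_e$ is taken from the system $\cS_x$ at the position $x$ of $e$.

\begin{lemma}\label{lem:patch}
After a negligible change of $\sigma$ on $A$, the operator \eqref{patched} with active set $A$ satisfies the hypotheses of Proposition \ref{prop:flow}. Its deviation exceeds $\e_k$ by at most a negligible amount.
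\end{lemma}

\begin{proof}
\underline{Step 1:} \emph{The local systems agree.} Let $x,x'$ be good with $|x-x'|_\infty\le L/4$, and let primes refer to $\cS_{x'}$. On the common active edges, $\xi=\sigma-\sigma'$ satisfies $|\xi_e|\le2\e_k$. By \eqref{compare} and \eqref{basic}, the rows and columns of $G-G'$ restricted to $\Lambda(x,0.6L)$ are $O(\e_k)$ in $\|\cdot\|_2$. By \eqref{compare} again, for $\ell\le L/2$ and active $a\in\Lambda(x,\ell)$,
\[
J_a\xi_aJ_a=s\sum_{e\in A_k\cap\Lambda(x,\ell+2R)}G_{ae}\xi_eG'_{ea}.
\]
Both statements hold up to negligible errors. The map of $\xi$ on the right has norm at most $\|K\|+C\e_k\le1/2$. So the $\ell^2$ norm of $\xi$ on $\Lambda(x,\ell)$ is at most half its norm on $\Lambda(x,\ell+2R)$, plus a negligible error. By iteration, $\xi$ is negligible on $\Lambda(x,L/4)$.

Now let $x$ be within $2L$ of $A$. The terms of \eqref{patched} and of $\cS_x$ differ negligibly on $\Lambda(x,L/4)$. By \eqref{compare}, so do their Green functions on $A_k\cap\Lambda(x,L/5)$. Between damped edges at distance greater than $R$, both $G$ and $G^0$ are negligible. Hence \eqref{patched} is $Cs^\alpha$-flat, has the stated deviation, and has negligible mismatch. In view of Lemma \ref{lem:reset}, it remains to check \eqref{iso} for \eqref{patched}, with a factor $1/2$ to spare.

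\step2 \emph{An inequality for sets.} Write $W=W_{s,A_k}$. For a box $\Lambda$, let $W_\Lambda$ contain only the cubes $Q\subset\Lambda$, and let $\cE_\Lambda$ contain only the pairs $a,b\in\Lambda$ of the first sum in \eqref{scalar}.

Let $S\subset A$. Call an $r$-cube full if more than half of its edges from $A_k$ lie in $S$. Call such an edge exceptional if it lies outside $S$ in a full cube, or inside $S$ in a cube that is not full. By (H4),
\be\label{count}
W(\one_S)\ge cs\big(\#\{\text{exceptional edges}\}+r^d\,\#\{\text{adjacent pairs of cubes, just one full}\}\big),
\ee
and the same holds locally. The isoperimetric inequality in $\Z^d$ gives
\be\label{Wiso}
W(\one_S)\ge cs\min\big(|S|,r|S|^{1-1/d}\big).
\ee

Fix $x$ within $2L$ of $A$. Let $p\in\{0,1\}$ be the more frequent value of $\one_S$ on $A_k\cap\Lambda(x,L/5)$, and let $N$ count the edges there with the other value. By \eqref{count} and the $\ell^1$ Poincar\'e inequality in a box, $sN\le CL\,W_{\Lambda(x,L)}(\one_S)$.

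Take a cutoff $\chi$ with Lipschitz constant $C/L$ that equals $1$ on $\Lambda(x,L/10)$ and is supported in $\Lambda(x,L/5)$. Apply (H3) to $h=\chi(\one_S-p)$ on $A_k$. By Step 1 and the last expression in \eqref{scalar}, the energies of $h$ for $\cS_x$ and for \eqref{patched} differ by a negligible multiple of $N$. For $a$ in the support of $\chi$ we have $\sum_b(c_{ab}+c_{ba})|\chi_a-\chi_b|^2\le CsR^2/L^2$. Therefore
\begin{align*}
W_{\Lambda(x,L/10)}(\one_S)&\le C\cE_{\Lambda(x,L)}(\one_S)+CR^2L^{-2}sN\\
&\le C\cE_{\Lambda(x,L)}(\one_S)+Cs^2\,W_{\Lambda(x,L)}(\one_S).
\end{align*}
For all other $x$ the left side vanishes, so this bound holds for every $x\in\Z^d$. We sum over $x$ and absorb the last term. This gives $W(\one_S)\le C\cE(\one_S)$. With \eqref{Wiso}, the first part of \eqref{iso} follows.

\step3 \emph{From sets to functions.} Fix a cube $Q$ and sum instead with the weight $\omega_x=e^{-{\rm dist}(x,Q)/L}$. For $e,e'\in A_k\cap Q$ we get
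\[
s|h_e-h_{e'}|\le C\sum_{a,b}\omega_ac_{ab}|h_a-h_b|,
\]
first for $h=\one_S$, and then by the coarea formula for every real $h$ supported in $A$. Apply Cauchy--Schwarz, use $\sum_bc_{ab}\le2$, and sum over $Q$. This gives $W(h)\le Cs^{-1}L^{2d}\cE(h)$, which extends to complex $h$.

On each $r$-cube let $\bar h$ be the mean of $h$ over $A_k$, or zero if the cube misses $A$. By (H4),
\[
\sum_{e\in A_k}|h_e-\bar h_e|^2+r^d\sum|\nabla\bar h|^2\le Cs^{-1}W(h),
\]
where the second sum runs over adjacent $r$-cubes. The Poincar\'e inequality for $\bar h$ on boxes of side comparable to $r(s')$ now yields
\[
W_{s',A}(h)\le Cs'r(s')^2s^{-1}W(h)\le Cs^{M/5-2-20d}\cE(h)\le\tfrac12\cE(h),
\]
provided that $M\ge200d$.
\end{proof}

\subsection{Probabilistic Part}

\begin{proof}[Proof of Proposition \ref{prop:msa}]
At stage $0$ all cells belong to $A_0$, no point is bad, and $\cS_x$ is given by Lemma \ref{lem:free}. Suppose that stage $k$ has been constructed. Write $s,L$ and $s',L'$ for the parameters of stages $k$ and $k+1$.

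Join two points of $\cB_k$ if their distance is at most $100L'$, and call the connected components \emph{islands}. An island is \emph{small} if it does not contain $3M$ points at mutual distances greater than $2L^2$. Its \emph{core} consists of the cells within $10L$ of it. We use two kinds of windows. Each point $x$ farther than $5L'$ from $\cB_k$ has the window $\Lambda(x,2L')$. Each small island has as its window its $10L'$-neighbourhood, and this window serves all points within $5L'$ of the island.

Reveal the $B_e$, $e\in A_k$, up to time $\lambda^2-s'$. In each window let $A$ consist of the cells of $A_k$ outside the core, if there is one. Apply Lemma \ref{lem:patch} and Proposition \ref{prop:flow}.

For a small island, next reveal the core completely and let $D$ be the union of its damped cells. Its bare cells carry $H_e(0)$ already. At level $s'$ we have $n=s^{-21d}$. So $2|D|\le CML^{2d}\le n$, the damping on $D$ is at least $c_0s\ge1/n$, and bare clusters have at most $s^{-2}\le n$ cells. If Proposition \ref{prop:flow} was successful, apply Proposition \ref{prop:remove}.

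Let $A_{k+1}$ be $A_k$ without these cores and the selected sets $U$. A point $x$ is good at stage $k+1$ if it has a window and all operations in that window were successful. In this case $\cS_x$ is the resulting system, with its active set reduced to $\Lambda(x,L')$. All choices are made by fixed measurable rules.

The removed cells lie within $L'$ of their island. So for good $x$, the final active set of its window agrees with $A_{k+1}$ on $\Lambda(x,L')$, and the two propositions give (H3). In an $r(s')$-cube the core and $U$ occupy a fraction $O((s')^{1/10})$, since $r(s')^d\ge(s')^{-6/5}$. The $r(s)$-cubes cut by its boundary occupy a fraction $O(r(s)/r(s'))$. This gives (H4).

The windows of different islands are disjoint, and their procedures can be run in parallel for $n^2+1$ rounds. In each round the set of revealed edges is determined by the past, and these edges leave the active set. This gives (H1).

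The new data at $x$ depend only on the old data and the Brownian motions within distance $CML'$. This gives the first part of (H2). If $x$ has no window, there are $3M$ bad points in $\Lambda(x,CML')$ at mutual distances greater than $2L^2$. By independence, this has probability at most
\[
(CML')^{3dM}(L')^{-6dM}\le\tfrac12(L')^{-2dM}=\tfrac12L_{k+2}^{-2d}.
\]
Given stage $k$, failure in the window of $x$ has negligible probability. This proves (H2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:final}

For almost every $E$, the boundary value $\cR_{00}(E+i0)$ exists and is finite almost surely, and $C_E:=\sup_{\eta>0}\bE\im\cR_{00}(E+i\eta)$ is finite. Fix such an $E\in I$. Let $k$ be large, and write $s=s_{k+1}$, $L=L_{k+1}$ and $\Lambda=\Lambda(0,L)$.

By (H2), with probability $1-o(1)$ the set $\cB_k$ misses $\Lambda(0,5L)$. Apply Lemma \ref{lem:patch} to $A=A_k\cap\Lambda(0,2L)$, and then Proposition \ref{prop:flow} as modified in Remark \ref{rem:speed}. With probability $1-o(1)$ we obtain a damped operator $\cH$ whose compression to $\Lambda$ is $H_\Lambda-E-\Sigma$. Here $H_\Lambda$ is the compression of the true operator \eqref{H}. If $V$ is the set of endpoints of active edges that lie in $\Lambda$, then
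\[
\Sigma=\one_V\Sigma\one_V,\qquad\|\Sigma\|\le Cs,\qquad\im\Sigma\ge c_0s\one_V.
\]
For $0<\zeta\le s$ let $F=(H_\Lambda-E-\Sigma-i\zeta)^{-1}$. The Ward identity gives $\|\one_VF\one_V\|\le C/s$ and $\|\one_VF\|\le C(s\zeta)^{-1/2}$. Hence
\be\label{FH}
\|\one_VF(H_\Lambda-E)\|\le C.
\ee

Let $x\in V\cap\Lambda(0,L/2)$. Take an adapted cutoff $\chi$ that equals $1$ on $\Lambda(x,2R)$ and is supported in $\Lambda(x,3R)$. Then
\[
F\delta_x=\chi\cH^{-1}\delta_x-F[\cH,\chi]\cH^{-1}\delta_x+i\zeta F\chi\cH^{-1}\delta_x.
\]
On $V$ the second term is negligible, and the third tends to zero with $\zeta$. Since $\im\cH^{-1}(x,x)\ge c_0$, it follows from \eqref{ward} and Lemma \ref{lem:ct} that for sufficiently small $\zeta$
\be\label{lower}
s\|\one_VF\delta_x\|^2\ge c\qquad\text{for all such }x.
\ee

Fix a small $\epsilon>0$ and let $z=E+i\epsilon s$. Let $S$ be the set of centres $x\in\Lambda(0,L/2)$ of active cells with $\im\cR_{xx}(z)\le\epsilon^2$. Let $\Pi$ be the spectral projection of $H_\Lambda$ onto $[E-\epsilon s,E+\epsilon s]$. By the ordinary Combes--Thomas estimate, $(H_\Lambda-z)^{-1}_{xx}=\cR_{xx}(z)+o(1)$ if $x$ is farther than $s^{-2}$ from the boundary. The boundary layer contributes $o(|\Lambda|)$ to the trace. So
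\[
{\rm rank}\,\Pi\le2\epsilon s\Big(\sum_{x\in\Lambda}\im\cR_{xx}(z)+o(|\Lambda|)\Big).
\]

Put $Y=\sqrt s\,\one_VF\one_S$ and $Y_1=\sqrt s\,\one_VF(1-\Pi)\one_S$. By \eqref{FH},
\[
\|Y_1\|_\HS^2\le Cs\sum_{x\in S}\|(H_\Lambda-z)^{-1}\delta_x\|^2\le(C\epsilon+o(1))|S|.
\]
Moreover $\|Y\|^2\le C/s$, and $Y=Y_1$ on a subspace of codimension at most ${\rm rank}\,\Pi$. With \eqref{lower} we obtain
\[
c|S|\le\|Y\|_\HS^2\le C\epsilon|S|+C\epsilon\sum_{x\in\Lambda}\im\cR_{xx}(z)+o(|\Lambda|).
\]
For small $\epsilon$ the first term on the right is absorbed. By (H4), all but a fraction $C\lambda^{2\alpha}+o(1)$ of the centres are active. Taking expectations and using stationarity gives
\[
\bP\big\{\im\cR_{00}(E+i\epsilon s_{k+1})\le\epsilon^2\big\}\le C\lambda^{2\alpha}+C\epsilon C_E+o(1).
\]
Let $k\to\infty$ and then $\epsilon\to0$. This proves \eqref{main}.

By ergodicity, for almost every $E\in I$ there is almost surely an $x$ with $0<\im\cR_{xx}(E+i0)<\infty$. By Fubini's theorem, almost surely this holds for almost every $E\in I$. Since $\pi^{-1}\im\cR_{xx}(E+i0)$ is the density of the absolutely continuous part of the spectral measure of $\delta_x$, the remaining assertions follow. \qed

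\appendix

\section{The initial scale}

\begin{lemma}\label{lem:free}
There is a $c_0>0$ such that the following holds for small $s=\lambda^2$ and all $E\in I$. There is a translation invariant damped operator with $\cH_e=H_e(s)-s\sigma$, whose Green function $G^0$ has bounded blocks and satisfies $\sigma=J_eG^0_{ee}J_e$. On every corner $\im\cH^{-1}\ge4c_0$. With $A$ the set of all edges, it is $s^\alpha$-flat, and $W_{s,A}(h)\le C\cE(h)$ for finitely supported scalar $h$.
\end{lemma}

\begin{proof}
Let $H_0$ be the adjacency operator, with symbol $\epsilon(k)=2\sum_j\cos k_j$. Its resolvent is $\cR^0(z)=i\int_0^\infty e^{-it(H_0-z)}dt$, and $|e^{-itH_0}(0,x)|=\prod_j|\mathsf J_{x_j}(2t)|$ with the Bessel functions $\mathsf J_m$. We use the standard bound
\be\label{bessel}
|\mathsf J_m(u)|\le Cu^{-1/4}\big|u-|m|\big|^{-1/4}\qquad(u\ge1).
\ee
Since $d\ge3$, each entry of $\cR^0(z)$ is continuous up to the real axis.

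The surface $\epsilon(k)=E$ is smooth near the point with all $k_j=\arccos(E/2d)$, and any two coordinates vary freely there. So $1,e^{\pm ik_i},e^{\pm ik_j}$, $i\ne j$, are linearly independent on it. By the coarea formula and Fatou's lemma, $\im\cR^0(E+i0)$ is positive definite on corners. By continuity it is at least $5c_0$ there for all $E\in I$, with some $c_0\in(0,1)$.

\emph{Self-consistency.} Take $\sigma=\left(\begin{smallmatrix}a&-b\\-b&a\end{smallmatrix}\right)$. Then $\cH=\tau(H_0-z)$ with $\tau=e^{-s/2}+sb$ and $z=(E+2dsa)/\tau$. We need $a$ and $b$ to be the diagonal and nearest neighbour entries of $\tau^{-1}\cR^0(z)$. The corresponding entries of $\cR^0(E+i0)$ satisfy $2db_0=1+Ea_0$. In a small ball around $(a_0,b_0)$ we have $z=E+O(s)$ and
\[
\im z=s(2d\im a-E\im b)+O(s^2)\ge cs.
\]
So Brouwer's theorem gives a solution. The bound on corners follows by continuity.

\emph{Fourth powers.} Split the time integral for $\cR^0(z)\delta_0$ at $T\ge1$. The first part has $\ell^2$ norm at most $T$. The second has $\ell^2$ norm at most $Cs^{-1/2}$. By H\"older's inequality for three Bessel factors and \eqref{bessel}, the entries of the second part are $O(T^{-1/2})$. Taking $T=1$ shows that $G^0$ has bounded blocks. Taking $T=s^{-1/5}$ gives
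\[
s\sum_x|\cR^0_{0x}(z)|^4\le C(sT^4+T^{-1})\le Cs^{1/5}.
\]

\emph{Products of two resolvents.} Let $\hat R(k)=(\epsilon(k)-z)^{-1}$. For $m\in\Z^d$ in a fixed finite set, consider
\[
I_+(q)=s\int e^{im\cdot k}\hat R(k)\hat R(k+q)\,dk,\qquad I_-(q)=s\int\hat R(k)\overline{\hat R(k+q)}\,dk.
\]
In the time representation the $k$ integral is a product of Bessel functions of bounded order. Hence
\[
|I_\pm(q)|\le Cs\int_0^\infty\!\!\int_0^\infty e^{-cs(t+t')}\prod_j\big(1+|t\pm t'e^{iq_j}|\big)^{-1/2}dt\,dt'.
\]
Let $\varrho_-$ and $\varrho_+$ be the distances of $q$ from $0$ and from $(\pi,\dots,\pi)$ on the torus. Each $|t\pm t'e^{iq_j}|$ is at least $|t-t'|$, and one of them is at least $c\varrho_\pm(t+t')$. Thus
\be\label{Ipm}
|I_\pm(q)|\le C(s/\varrho_\pm)^{1/2}\log(1/s).
\ee
If $\varrho_+\le c$, then $|\epsilon(k)+\epsilon(k+q)|\le|E|/2$. So one of the two factors in $I_+$ is bounded, and $|I_+|\le Cs\int|\hat R|\le Cs^{1/2}$. The entries of the Fourier symbol of $K$ are bounded multiples of integrals $I_+$. Hence $\|K\|\le Cs^{1/2}\log(1/s)$, which completes the proof of flatness.

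\emph{The energy.} The kernel $p(x)=s|\cR^0_{0x}(z)|^2$ has total mass of order one. By \eqref{Ipm},
\[
\psi(q):=\sum_xp(x)(1-\cos q\cdot x)\ge c\qquad\text{if }\varrho_-\ge1/r.
\]
Since $\psi(lq)\le l^2\psi(q)$ for integers $l$, it follows that $\psi(q)\ge c\min(1,r^2\varrho_-^2)$ for all $q$.

Write $h_j(x)$ for the value of $h$ on the edge that starts at $x$ in direction $j$, and let $\bar h=d^{-1}\sum_jh_j$. By \eqref{scalar},
\[
\cE(h)\ge cs\sum_{j,j',x,y}p(x-y)|h_j(x)-h_{j'}(y)|^2
\ge cs\Big(\sum_{j,x}|h_j(x)-\bar h(x)|^2+\int\psi(q)|\hat{\bar h}(q)|^2dq\Big).
\]
By the lower bound on $\psi$, the last integral is at least $cr^{-d}\sum_{|x-y|_\infty\le3r}|\bar h(x)-\bar h(y)|^2$. So the right side is at least $cW_{s,A}(h)$.
\end{proof}

\section{Combes--Thomas decay estimate}\label{app:ct}

A real function $\chi$ on $\Z^d$ is \emph{adapted} to a damped operator if it is constant on the vertex set of each bare cluster. Then $[\cH,\chi]$ is supported on damped edges. Different clusters have disjoint vertex sets, of diameter $O(s^{-2})$. So any function can be made adapted by replacing it, on each cluster, by one of its values there.

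\begin{lemma}\label{lem:ct}
A damped operator at level $s$ is invertible, and for damped edges $a,b$
\[
|G_{ab}|\le Cs^{-1}\exp\big(-cs^3\,{\rm dist}(a,b)\big).
\]
Suppose that $\cH$ and $\cH'$ have the same bare cells, with the same terms on them, in $\Lambda(x,\ell+3R)$. Then for damped $a,b\in\Lambda(x,\ell)$, up to a negligible error,
\be\label{compare}
G_{ab}-G'_{ab}=\sum_{e\in\Lambda(x,\ell+2R)}G_{ae}(\cH'_e-\cH_e)G'_{eb}.
\ee
\end{lemma}

\begin{proof}
Let $V$ be the vertex set of the damped cells. Its complement is finite, and $-\im\cH\ge c_0s\one_V$. So $\cH$ is a finite rank perturbation of an invertible operator. A vector $u$ in its kernel vanishes on $V$, and so has finite support. If $u\ne0$, take a point of the support with maximal first coordinate. Then $\cH u\ne0$ at the next point in that direction, because no hopping entry vanishes. Hence $\cH$ is invertible. The Ward identity gives $\|\one_V\cH^{-1}\one_V\|\le(c_0s)^{-1}$.

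Let $\chi$ be an adapted version of $cs^3\min({\rm dist}(\cdot,b),{\rm dist}(a,b))$. It differs from this function by at most $Ccs$. So $e^\chi\cH e^{-\chi}=\cH+\one_VX\one_V$ with $\|X\|\le c_0s/2$, if $c$ is small. The resolvent identity yields $\|\one_Ve^\chi\cH^{-1}e^{-\chi}\one_V\|\le2(c_0s)^{-1}$. This proves the decay estimate.

For \eqref{compare}, take an adapted cutoff $\chi$ that equals $1$ on $\Lambda(x,\ell+R)$ and is supported in $\Lambda(x,\ell+2R)$. Then
\[
\cH^{-1}\chi-\chi(\cH')^{-1}=\cH^{-1}\big((\cH'-\cH)\chi-[\cH',\chi]\big)(\cH')^{-1}.
\]
Only damped edges occur in the bracket. By the decay estimate, those on which $\chi$ is not identically one contribute a negligible amount.
\end{proof}

\end{document}
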